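# Locally indicable groups need not be Lewin

Claude

*Autonomous unpublished manuscript*

**Abstract.** Jaikin-Zapirain conjectured that the group algebra of a locally indicable group has a Hughes-free division ring of fractions, and that this division ring is universal. We disprove the conjecture. Our counterexample is a hyperbolic small cancellation group whose group algebra has no universal division ring of fractions over any field. We also show that amenability is exactly the hypothesis needed in the known extension theorems. As applications, we construct finitely presented locally indicable groups whose $\ell^2$-Betti numbers exceed their Betti numbers, and a knot with a locally indicable cover that is not $\ell^2$-acyclic.

## 1. Introduction

A group is *locally indicable* if each of its non-trivial finitely generated subgroups maps onto $\mathbb Z$. Jaikin-Zapirain and López-Álvarez [JL] proved that, for such a group $G$, the division closure $\mathcal D_G$ of $\mathbb QG$ in the algebra of affiliated operators is a division ring. It is the unique Hughes-free division ring of fractions of $\mathbb QG$ [Hu]. The $\ell^2$-Betti numbers of a free $G$-complex are the dimensions of its homology with coefficients in $\mathcal D_G$.

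A division ring of fractions $D$ of a ring $R$ is *universal* if, for every homomorphism from $R$ to a division ring $D'$, every matrix over $R$ has rank over $D$ at least as large as its rank over $D'$. A locally indicable group is *Lewin* if each of its crossed products with a division ring has a Hughes-free division ring of fractions that is universal.

**Conjecture** (Jaikin-Zapirain [J, Conjecture 1]). *Every locally indicable group is Lewin.*

The Lewin property allows one to compare $\ell^2$-invariants with classical ones. Applied to the augmentation $\varepsilon\colon\mathbb QG\to\mathbb Q$, it gives
$$b_i^{(2)}(C)\le \dim_{\mathbb Q}H_i(\mathbb Q\otimes_G C)\tag{1}$$
for every complex $C$ of free $\mathbb QG$-modules with $C_i$ finitely generated. Kielak and Sun [KS] prove their twisting theorem for all locally indicable groups, but use the Lewin property to bound twisted Alexander norms by the Thurston norm. Sánchez-Peralta [SP] uses it to solve Simon's knot genus problem.

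### Previous results

Local indicability is necessary for $\mathbb QG$ to have a universal division ring of fractions [J, Proposition 4.1]. In the other direction:

- Lewin [Le] proved universality for group algebras of free groups.
- Jaikin-Zapirain proved the conjecture for amenable locally indicable groups, residually torsion-free nilpotent groups and free-by-cyclic groups. He also showed that an extension with Lewin kernel and amenable locally indicable quotient is Lewin [J, Theorems 1.1 and 3.7].
- Sánchez-Peralta [SP] proved it for locally indicable $3$-manifold groups.

Related $\ell^2$-acyclicity theorems, under solvability or amenability hypotheses, are due to Cochran–Orr–Teichner [COT], Cha–Orr [CO, Theorem 6.6] and Friedl–Lück [FL]. Fisher and Lodha [FLo] recently disproved the Osin–Thom bound on $b_1^{(2)}$. Their groups are not finitely generated, so they do not contradict (1).

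### New results

**Theorem A.** *There are a locally indicable group $G$, given by a $C'(1/6)$ presentation with $6$ generators and $12$ relators, and a matrix $A\in M_{12}(\mathbb ZG)$, such that:*

1. *$\varepsilon(A)$ is the identity matrix;*
2. *$A$ is singular over every division ring whose multiplicative group contains $G$.*

*For every field $k$, the algebra $kG$ has a Hughes-free division ring of fractions but no universal one. The group $G$ is hyperbolic and virtually compact special. It is not Lewin, although it has a Lewin subgroup of finite index.*

The same failure occurs over every non-amenable quotient.

**Theorem B.** *A countable group $Q$ is amenable if and only if the following holds. For every extension $1\to K\to E\to Q\to1$ with $K$ metabelian and locally indicable, every square matrix over $\mathbb QE$ that maps to the identity matrix over $\mathbb QQ$ acts injectively on columns with entries in $\ell^2E$.*

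*In particular, a countable locally indicable group $Q$ is amenable if and only if all these extensions $E$ are Lewin.*

The new part is the construction for non-amenable $Q$. It shows that the class of Lewin groups is not closed under extensions.

Inequality (1) also fails for classifying spaces and for knot exteriors.

**Theorem C.**

1. *For every $m\ge1$ there is a finitely presented locally indicable group $\Gamma_m$ with $b_1(\Gamma_m)=4$, $b_2(\Gamma_m)=8$ and $b_2^{(2)}(\Gamma_m)\ge m-7$.*
2. *There is a locally indicable group $\Gamma$ with a finite $4$-dimensional classifying space such that $H_4(\Gamma;\mathbb Z)=0$ and $b_4^{(2)}(\Gamma)>0$.*

**Theorem D.** *There is a knot in $S^3$ whose exterior has a regular cover with locally indicable deck group and positive first $\ell^2$-Betti number.*

By [COT], this cannot happen for a poly-(torsion-free abelian) deck group.

### Conventions and standard facts

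All groups are countable. If $N$ is normal in $G$, then $I_N$ is the ideal of the group ring of $G$ generated by the elements $g-1$ with $g\in N$. For locally indicable groups $H\le G$ we have $\mathcal D_H\subseteq\mathcal D_G$. We use three facts repeatedly.

**(L1)** Local indicability passes to subgroups, extensions, free products and direct limits. For direct limits, note that a finitely generated subgroup of the limit is a limit of epimorphisms between finitely generated subgroups, along which the abelianizations stabilize.

**(L2)** Torsion-free one-relator groups are locally indicable. So is an amalgam of two locally indicable groups over an infinite cyclic subgroup. See [Br] and [Ho, Theorem 4.2].

**(L3)** Suppose $H=K\rtimes C$ and $C\le R$. By Bass–Serre theory, the kernel of the retraction $R*_CH\to R$ is the free product of the groups $gKg^{-1}$, for $gC\in R/C$. In particular, $R*_CH$ is locally indicable if $R$ and $H$ are.

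## 2. The groups

Call a word $r(x,y)$ *admissible* if it is cyclically reduced, involves $y$, and has exponent sum $1$ in $x$ and $0$ in $y$. An example is $x^2yx^{-1}y^{-1}$.

An admissible word is not a proper power, so $\langle x,y\mid r\rangle$ is torsion-free and hence locally indicable. In this group $x$ lies in the commutator subgroup, and it has infinite order by the Freiheitssatz.

Let $\Delta$ be an oriented simple graph, with an admissible word $r_{fe}$ attached to each arrow $f\to e$. Following the pattern of Higman's group, put
$$N_\Delta=\langle\, x_e\ \ (e\text{ a vertex})\mid r_{fe}(x_e,x_f)\ \ (f\to e\text{ an arrow})\,\rangle .$$
For a set $Z$ of vertices, write $\langle Z\rangle=\langle x_e:e\in Z\rangle$. Call $Z$ *independent* if no arrow joins two of its elements.

**Lemma 2.1.** *Suppose that $\Delta$ has no directed cycles and that its underlying graph has no triangles. Then:*

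(a) *$N_\Delta$ is locally indicable;*

(b) *if $Z\cap Z'=\emptyset$, then $\langle Z\rangle\cap\langle Z'\rangle=1$;*

(c) *if $Z$ is independent, then $(x_e)_{e\in Z}$ is a free basis of $\langle Z\rangle$.*

*Proof.* All three statements pass to direct limits, so we may assume that $\Delta$ is finite. We induct on the number of vertices, starting with the empty graph.

Choose a vertex $e$ with no outgoing arrow. Let $Y$ be its set of neighbours, and put $R=N_{\Delta-e}$. Since there are no triangles, $Y$ is independent. By induction it generates a free group $F(Y)\le R$. Put
$$H=\langle\, x_e,\ x_f\ (f\in Y)\mid r_{fe}(x_e,x_f)\ (f\in Y)\,\rangle .$$
This is an amalgam of the corresponding one-relator groups over $\langle x_e\rangle$, or is $\langle x_e\rangle$ itself if $Y$ is empty. Thus $H$ is locally indicable, and $x_e$ has infinite order in it. Killing $x_e$ shows that $H=K\rtimes F(Y)$, where $K$ is the normal closure of $x_e$. Since $N_\Delta=R*_{F(Y)}H$, statement (a) follows from (L3).

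For (b), we may assume $e\notin Z'$. An element of $\langle Z\rangle\cap\langle Z'\rangle$ is fixed by the retraction onto $R$. It therefore lies in $\langle Z\setminus\{e\}\rangle\cap\langle Z'\rangle$, which is trivial by induction.

For (c), it suffices to consider an independent set $Z\sqcup\{e\}$. Then $Z\cap Y=\emptyset$, so by (b) the elements of $\langle Z\rangle$ lie in distinct cosets of $F(Y)$. By (L3), the conjugates $gx_eg^{-1}$ with $g\in\langle Z\rangle$ lie in distinct free factors of the kernel of the retraction. They therefore form a free basis of the subgroup they generate. It follows that $\langle Z\rangle*\langle x_e\rangle$ injects into $N_\Delta$. ∎

Let $F$ be the free group on $s,t$. Put $\Lambda=\{s,s^{-1},t,t^{-1}\}$, and write $\bar\mu=\mu^{-1}$ for $\mu\in\Lambda$. For each of the twelve ordered pairs $\lambda\ne\mu$ in $\Lambda$, choose an admissible word $r_{\lambda\mu}$. Define
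$$G=\langle\, s,t,\ x_\lambda\ (\lambda\in\Lambda)\mid r_{\lambda\mu}(x_\lambda,y_\mu)\ \ (\lambda\ne\mu)\,\rangle,\qquad y_\mu:=\mu\, x_{\bar\mu}\,\mu^{-1}.\tag{2}$$
Killing the $x_\lambda$ gives a retraction onto $F$. Let $N$ be its kernel, so that $G=N\rtimes F$.

**Proposition 2.2.** *The group $G$ is locally indicable, the group $N$ is perfect, and $x_\lambda\neq1$ for every $\lambda$.*

*Proof.* By Reidemeister–Schreier, $N$ is presented by the generators $wx_\lambda w^{-1}$, for $w\in F$, and the $F$-conjugates of the twelve relators. Label $wx_\lambda w^{-1}$ by the oriented edge from $w$ to $w\lambda$ in the Cayley tree of $F$. Then $wy_\mu w^{-1}$ is labelled by the edge from $w\mu$ to $w$.

Thus $N=N_\Delta$ for the following graph $\Delta$. Its vertices are the oriented edges of the tree, and there is an arrow $f\to e$ when $f$ followed by $e$ is a path without backtracking.

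A tree has no closed path without backtracking, so $\Delta$ has no directed cycle. The parity of the length of an edge's initial vertex gives a $2$-colouring of $\Delta$, so there are no triangles. By Lemma 2.1, $N$ is locally indicable and its generators are non-trivial. By (L1), $G$ is locally indicable. Finally, every vertex of $\Delta$ has an incoming arrow, so every generator of $N$ lies in $[N,N]$. ∎

## 3. The matrix

Let $a_{\lambda\mu},b_{\lambda\mu}\in\mathbb ZN$ be the Fox derivatives $\partial r_{\lambda\mu}/\partial x$ and $\partial r_{\lambda\mu}/\partial y$, evaluated at $(x_\lambda,y_\mu)$. The fundamental formula of Fox calculus and the conditions on exponent sums give
$$a_{\lambda\mu}(x_\lambda-1)+b_{\lambda\mu}(y_\mu-1)=0,\qquad \varepsilon(a_{\lambda\mu})=1,\qquad\varepsilon(b_{\lambda\mu})=0.\tag{3}$$
Define $A\in M_{12}(\mathbb ZG)$ by its action on columns $\xi=(\xi_{\lambda\mu})_{\lambda\ne\mu}$:
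$$(A\xi)_{\lambda\mu}=a_{\lambda\mu}\,\xi_{\lambda\mu}-b_{\lambda\mu}\,\mu\sum_{\nu\ne\bar\mu}\xi_{\bar\mu\nu}.$$
By (3), $A$ is congruent to the identity matrix modulo $I_N$.

**Proposition 3.1.** *Let $\mathbb ZG\to D$ be a homomorphism to a division ring under which no $x_\lambda$ maps to $1$. Then $A$ is singular over $D$.*

*Proof.* The equation
$$(1+s^{-1})v_s+(1+t^{-1})v_t=0$$
is a single linear equation in two unknowns, so it has a non-zero solution in $D^2$. Put $v_{\bar s}=s^{-1}v_s$ and $v_{\bar t}=t^{-1}v_t$. Then
$$\sum_{\nu\in\Lambda}v_\nu=0,\qquad v_\mu=\mu v_{\bar\mu}\quad(\mu\in\Lambda).$$
Set $\xi_{\lambda\mu}=(x_\lambda-1)v_\mu$. The column $\xi$ is non-zero, and
$$-\mu\sum_{\nu\neq\bar\mu}\xi_{\bar\mu\nu}=\mu(x_{\bar\mu}-1)v_{\bar\mu}=(y_\mu-1)v_\mu .$$
By (3),
$$(A\xi)_{\lambda\mu}=\bigl(a_{\lambda\mu}(x_\lambda-1)+b_{\lambda\mu}(y_\mu-1)\bigr)v_\mu=0. \qquad ∎$$

Every choice of admissible words therefore gives a counterexample to the conjecture. The simplest is
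$$\bigl\langle\, s,t,x_\lambda\ \bigm|\ y_\mu x_\lambda y_\mu^{-1}=x_\lambda^2\ \ (\lambda\ne\mu)\,\bigr\rangle .$$
To obtain a hyperbolic group we use longer words, as in the Rips construction.

**Proof of Theorem A.** Take each $r_{\lambda\mu}$ of the form
$$\prod_{i=1}^{12}x^{p_i}y^{q_i},\qquad \sum_i p_i=1,\quad \sum_i q_i=0.$$
Choose the $288$ exponents in the twelve words so that their absolute values are distinct and lie in $[1000,2000]$. For instance, divide the $72$ quadruples
$$(c,\,-c-2,\,-c-4,\,c+6),\qquad c=1000,1008,\dots,1568,$$
equally among the $24$ lists of exponents. Then add $1$ to $p_1$ in each word.

The relators in (2) become the cyclically reduced words
$$\prod_{i=1}^{12}x_\lambda^{p_i}\,\mu\, x_{\bar\mu}^{q_i}\,\mu^{-1}.$$
Each has length at least $24024$, and none is a proper power. A subword containing two letters from $\Lambda$ contains a whole $x$-syllable between two such letters. The exponent of this syllable determines the relator, its orientation and the position of the subword. Hence a piece contains at most one letter from $\Lambda$, and has length at most $4001<24024/6$.

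The presentation is thus $C'(1/6)$. So $G$ is hyperbolic and its presentation complex is aspherical. Propositions 2.2 and 3.1 give local indicability and the two properties of $A$.

Let $k$ be a field. The matrix $A$ has rank $12$ under the augmentation $kG\to k$, and rank at most $11$ over any division ring containing $kG$. So $kG$ has no universal division ring of fractions.

By Wise [Wi] and Agol [Ag], finitely presented $C'(1/6)$ groups are virtually compact special. Fisher and Sánchez-Peralta [FS] proved that group algebras of locally indicable virtually compact special groups have Hughes-free division rings of fractions. Finally, a finite-index subgroup of $G$ embeds in a right-angled Artin group [HW]. That subgroup is residually torsion-free nilpotent [DK], and hence Lewin [J]. ∎

From now on, $G$ denotes this small cancellation group. It has $b_1(G)=2$ and Euler characteristic $7$, so $b_2(G)=8$.

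**Remark 3.2.** The comparison of determinant degrees that underlies the Alexander–Thurston inequality in [KS] also fails without the Lewin hypothesis. Consider the matrix $1-zA$ over the group ring of $G\times\langle z\rangle$. After abelianization its determinant is $(1-z)^{12}$. Over the Hughes-free division ring, the Fitting decomposition of the singular matrix $A$ shows that its Dieudonné determinant has $z$-degree at most $11$.

## 4. Amenability: proof of Theorem B

Suppose first that $Q$ is amenable, so that $E$ is amenable. Howie and Schneebeli [HS] proved that, for locally indicable $K$, a map of free $\mathbb QK$-modules is injective if it is injective on coinvariants. A $d\times d$ matrix as in the theorem is therefore injective on $(\mathbb QE)^d$. For amenable $E$, this implies injectivity on $(\ell^2E)^d$ by dimension-flatness [Lü, Theorem 6.37]. This is the argument of [CO].

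Now let $Q$ be non-amenable. We replace the tree of Section 2 by an expander code in the style of Sipser–Spielman [SS]. Bartholdi [Ba] used a related combination of expansion and linear algebra to characterize amenability.

**Step 1: a code on $Q$.** By Kesten's criterion [Ke], some average of finitely many elements of $Q$ has norm less than $1$ on $\ell^2Q$. Taking a power gives a list $q_1,\dots,q_n$, possibly with repetitions, such that
$$\Bigl\|\sum_i q_i\Bigr\|<n/2.$$
Form a graph with vertex set $Q$ and edge set $\mathcal E=Q\times\{1,\dots,n\}$, where $(w,i)$ joins $w$ to $wq_i$. List the edges at $w$, counting loops twice, as
$$e_i(w)=(w,i),\qquad e_{n+i}(w)=(wq_i^{-1},i)\qquad(1\le i\le n).$$

Given $u_1,\dots,u_n\in\ell^2Q$, put $v_{(w,i)}=wu_i$. Consider the equations
$$\sum_{i=1}^{2n}i^{\,j}\,v_{e_i(w)}=0\qquad(0\le j\le n-2).\tag{4}$$
For $w=1$, these are $n-1$ equations over $\mathbb ZQ$ in $n$ unknowns. By counting von Neumann dimensions, they have a non-zero solution, which we fix. Left translation gives (4) for every $w$. By the Vandermonde determinant, any $n-1$ of the $2n$ vectors $v_{e_i(w)}$ are rational linear combinations of the others.

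Let $\Omega$ be the set of pairs $(e,R)$ such that $e$ is an edge, $R$ is a set of edges each sharing a vertex with $e$, and
$$e\notin R,\qquad v_e\in\operatorname{span}_{\mathbb Q}\{v_f:f\in R\}.$$
Each edge occurs in only finitely many pairs, and $Q$ acts on $\Omega$ with finitely many orbits. We claim:

> $(*)$ For every non-empty finite set $X\subseteq\mathcal E$, there is $(e,R)\in\Omega$ with $e\in X$ and $R\cap X=\emptyset$.

Indeed, let $Y$ be the set of endpoints of edges in $X$. Then
$$|X|\le\sum_i|Yq_i\cap Y|<n|Y|/2.$$
So at some $w\in Y$, the number of indices $i$ with $e_i(w)\in X$ lies between $1$ and $n-1$. Take for $e$ an edge of $X$ at $w$, and for $R$ the set of edges at $w$ outside $X$. This proves $(*)$. Taking $X=\{e\}$ shows that every edge $e$ is the first entry of some pair.

**Step 2: the kernel.** Define affine transformations of $\mathbb Z^\Omega$ as follows.

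- For $\omega\in\Omega$, the map $z_\omega$ adds $2$ to coordinate $\omega$.
- For $f\in\mathcal E$, the map $h_f$ adds $1$ to each coordinate $(f,R)$, and negates each coordinate $(e,R)$ with $f\in R$.

All other coordinates are fixed. Let $K$ be the group these maps generate. It lies in a direct sum of infinite dihedral groups, so it is metabelian. Each $h_e$ has infinite order, and
$$h_e^2=\prod_{R:\,(e,R)\in\Omega}z_{(e,R)},\qquad h_f\,z_{(e,R)}\,h_f^{-1}=z_{(e,R)}^{-1}\quad(f\in R).\tag{5}$$

An element $g\in K$ acts on coordinate $\omega$ by $a\mapsto\pm a+c_\omega(g)$. Both the sign and $c_\omega\bmod 2$ are homomorphisms. Checking on generators gives two facts:

- $\pi_e:=c_{(e,R)}\bmod2$ does not depend on $R$;
- the sign of $g$ at $(e,R)$ is $\prod_{f\in R}(-1)^{\pi_f(g)}$.

Let $H\le K$ be non-trivial and finitely generated. The set $X=\{e:\pi_e(H)\ne0\}$ is finite. If it is empty, then $H$ consists of translations and is free abelian. Otherwise, choose $(e,R)$ as in $(*)$. Then $H$ acts on this coordinate by translations, at least one of which is odd. In both cases $H$ maps onto $\mathbb Z$. Hence $K$ is locally indicable.

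**Step 3: the matrix.** The action of $Q$ on $\Omega$ defines a group $E=K\rtimes Q$. Regard $\ell^2Q$ as a subspace of $\ell^2E$. Let $M\subseteq\ell^2E$ be the left $\mathbb QE$-module generated by the vectors
$$(h_e-1)v_e\quad(e\in\mathcal E),\qquad (z_{(e,R)}-1)v_f\quad\bigl((e,R)\in\Omega,\ f\in R\bigr).$$
They form finitely many $Q$-orbits, so $M$ is finitely generated. It is non-zero, because some $v_e$ is non-zero and an element of infinite order fixes no non-zero vector of $\ell^2E$.

We show that $M=I_KM$. For $v\in\ell^2E$, put $S_v=\{g\in K:(g-1)v\in M\}$. The identity
$$(gh-1)v=(g-1)v+g(h-1)v$$
shows that $S_v$ is a subgroup, and that $g\mapsto(g-1)v$ induces a homomorphism $\delta_v$ from $S_v$ to the rational vector space $M/I_KM$.

Let $(e,R)\in\Omega$ and $f\in R$. Both $h_f$ and $z_{(e,R)}$ lie in $S_{v_f}$, so the second relation in (5) gives $\delta_{v_f}(z_{(e,R)})=0$. Thus $(z_{(e,R)}-1)v_f\in I_KM$. Since $v_e$ is a rational combination of these $v_f$, we also have
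$$(z_{(e,R)}-1)v_e\in I_KM.$$
The first relation in (5) now gives $\delta_{v_e}(h_e)=0$. All generators of $M$ therefore lie in $I_KM$.

Let $\xi\neq0$ be a finite column of generators of $M$. Then $\xi=C\xi$ for a square matrix $C$ over $I_K$. The matrix $1-C$ maps to the identity over $\mathbb QQ$ and is not injective. This proves the first assertion.

For the second, suppose that $Q$ is locally indicable. Then so is every extension $E$ in the theorem. If $Q$ is amenable, all these extensions are Lewin by [J]. If not, the matrix $1-C$ is singular over $\mathcal D_E$ and has identity augmentation, so the group $E$ just constructed is not Lewin. ∎

## 5. Betti numbers: proof of Theorem C

### Part (1)

We use a group-theoretic version of Proposition 3.1, in which new generators $\tau_\mu$ replace the vectors $v_\mu$. Put
$$U=\langle\, G,\tau_s,\tau_t\mid \tau_s\tau_{\bar s}\tau_t\tau_{\bar t}\,\rangle,\qquad \tau_{\bar s}:=s^{-1}\tau_ss,\quad\tau_{\bar t}:=t^{-1}\tau_tt .$$
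Let $C$ be the normal closure in $U$ of the sixteen commutators $[x_\lambda,\tau_\mu]$, and put $P=U/C$. This group is finitely presented and retracts onto $G$.

**Lemma 5.1.** *The group $P$ is locally indicable. Moreover,*
$$H_1(P;\mathbb Q)=H_1(G;\mathbb Q)\oplus\mathbb Q\,[\tau_s],\qquad H_2(P;\mathbb Q)=H_2(G;\mathbb Q),$$
*with $[\tau_s]\neq0$.*

*Proof.* Let $X$ be the free group on the four $x_\lambda$. For $\mu\in\{s,t\}$, let $H_\mu$ be the group with eight generators $x_\lambda,x'_\lambda$ and six relators
$$r_{\lambda\mu}(x_\lambda,x'_{\bar\mu})\quad(\lambda\ne\mu),\qquad r_{\lambda\bar\mu}(x'_\lambda,x_\mu)\quad(\lambda\ne\bar\mu).$$
By Lemma 2.1(c), the maps $x_\lambda\mapsto x_\lambda$ and $x_\lambda\mapsto x_\lambda'$ both embed $X$ in $H_\mu$. Setting $x'_\lambda=\mu x_\lambda\mu^{-1}$ exhibits (2) as the fundamental group of a graph of groups, with vertex groups $X,H_s,H_t$ and four edge groups equal to $X$. In its Bass–Serre tree, the vertex $gX$ has exactly the four neighbours
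$$gH_s,\quad gs^{-1}H_s,\quad gH_t,\quad gt^{-1}H_t.$$

The commutator relations of $P$ say precisely that $\tau_s$ centralizes $H_s$ and $\tau_t$ centralizes $H_t$. Hence the kernel of $P\to G$ has one generator $g\tau_\mu g^{-1}$ for each vertex $gH_\mu$. It has one relator for each vertex $gX$, namely the product of the four neighbouring generators. It is therefore a tree product of free groups amalgamated over infinite cyclic subgroups. By (L1) and (L2), $P$ is locally indicable.

Next we show that $C=[C,U]$. Work in $U/[C,U]$, where the image of $C$ is central. This image contains $[x_\lambda,\tau_\mu]$ and also
$$[y_\mu,\tau_\mu]=\mu[x_{\bar\mu},\tau_{\bar\mu}]\mu^{-1}.$$
So $g\mapsto[g,\tau_\mu]$ is a homomorphism from $\langle x_\lambda,y_\mu\rangle$ to the centre. For $\lambda\ne\mu$ it kills $x_\lambda$, which lies in the commutator subgroup of $\langle x_\lambda,y_\mu\rangle$. Thus $x_\lambda$ commutes with three of the $\tau_\mu$. The fourth is a word in these three, so all sixteen commutators vanish. Hence $C=[C,U]$.

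By the five-term exact sequence, $H_1(U)\to H_1(P)$ is an isomorphism and $H_2(U)\to H_2(P)$ is onto. The additional relator of $U$ has exponent sums $(2,2)$ in $(\tau_s,\tau_t)$. This gives the formula for $H_1$, and shows that $H_2(G;\mathbb Q)\to H_2(U;\mathbb Q)$ is onto. The formula for $H_2$ follows, because $G$ is a retract of $P$. ∎

Let $P_m$ be the amalgam of $m$ copies of $P$ over $\langle\tau_s\rangle$. It is locally indicable, and it retracts onto the free product $G_m$ of $m$ copies of $G$. Lemma 5.1 and Mayer–Vietoris give
$$H_1(P_m,G_m;\mathbb Q)=\mathbb Q,\qquad H_2(P_m,G_m;\mathbb Q)=0.$$
Embed $G_m$ in $R=G*\mathbb Z$, using conjugates of $G$ by distinct elements of $\mathbb Z$. Define
$$\Gamma_m=R*_{G_m}P_m .$$
This group is finitely presented, retracts onto $R$, and is locally indicable by (L3). By excision, $b_1(\Gamma_m)=b_1(R)+1=4$ and $b_2(\Gamma_m)=b_2(R)=8$.

Put $\mathcal D=\mathcal D_{\Gamma_m}$. Let $\Phi\le G_m$ be the free group generated by the $m$ copies of $x_s$. Then $H_1(\Phi;\mathcal D)$ has dimension $m-1$.

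This space injects into $H_1(G_m;\mathcal D)$. To see this, recall that $H_1(S;\mathcal D)$ is the kernel of $\mathcal D\otimes_S I_S\to\mathcal D$, where $I_S$ is the augmentation ideal of $\mathbb ZS$. For a free product, $\mathcal D\otimes_S I_S$ is the direct sum of the corresponding spaces for the factors. The $m$ elements $1\otimes(x_s-1)$ are non-zero and lie in different summands, which proves the injectivity.

On the other hand, $H_1(\Phi;\mathcal D)$ maps to zero in $H_1(P_m;\mathcal D)$. The map factors through the homology of $\Phi\times\langle\tau_s\rangle$, which vanishes because $\tau_s-1$ is invertible in $\mathcal D$.

Finally, $\dim H_1(R;\mathcal D)\le6$, since $R$ has seven generators. The exact sequence
$$H_2(\Gamma_m;\mathcal D)\to H_1(G_m;\mathcal D)\to H_1(R;\mathcal D)\oplus H_1(P_m;\mathcal D)$$
now gives $b_2^{(2)}(\Gamma_m)\ge(m-1)-6$. ∎

### Part (2)

Let $B$ be the block sum of $13$ copies of $A$, and write its entries as $B_{ij}=\sum_g B_{ij}(g)\,g$. Form a presentation complex $Y$ on the six generators of $G$ and further generators $z_1,\dots,z_{156}$. Its only relators are
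$$\prod_j\prod_g\bigl(\hat g\,z_j\,\hat g^{-1}\bigr)^{B_{ij}(g)}\qquad(1\le i\le156),$$
where $\hat g$ is a word representing $g$. Killing the $z_j$ defines an epimorphism $\pi_1Y\to G$. The associated cover $L$ has second boundary matrix $(0\ \ B)$. By Theorem A,
$$H_2(Y;\mathbb Q)=0,\qquad \dim H_2(\mathcal D_G\otimes_GC_*(L))\ge13.\tag{6}$$

Triangulate $Y$ and subdivide barycentrically, so that $L$ is a flag $2$-complex. Let $\mathcal A_L$ be its right-angled Artin group, and put $W=\mathcal A_L\rtimes G$. Right-angled Artin groups are locally indicable, so $W$ is too.

The group $W$ acts on the universal cover of the Salvetti complex of $\mathcal A_L$, which is a contractible $3$-dimensional cube complex. There is one orbit of vertices, with stabilizer $G$. The other cubes form finitely many free orbits. So $W$ has a finite $3$-dimensional classifying space, obtained from that of $G$ by attaching one $(j+1)$-cell for each $j$-simplex of $Y$.

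The relative chain modules are $\mathbb ZW\otimes_GC_j(L)$. For a simplex $\sigma=(u_0,\dots,u_j)$ with $j\ge1$ and faces $\sigma_i$, the boundary is
$$\partial(1\otimes\sigma)=\sum_i(-1)^i(u_i-1)\otimes\sigma_i .$$
Let $V$ be a right $W$-module on which $u-1$ is invertible for every vertex $u$ of $L$. The rescaling
$$v\otimes\sigma\longmapsto v\prod_{u\in\sigma}(u-1)\otimes\sigma$$
is an isomorphism that turns this boundary into the simplicial one; compare Davis–Leary [DL]. Since $G$ is $2$-dimensional, the sequence of the pair $(W,G)$ gives an exact sequence
$$0\to H_3(W;V)\to H_2(V\otimes_GC_*(L))\to H_2(G;V).$$

Take first $V=\mathcal D_W$. The last term has dimension at most $12$, so (6) gives $b_3^{(2)}(W)\ge1$. Next take $V=\mathbb Q_\chi$, where $\chi\colon W\to\{\pm1\}$ sends every vertex of $L$ to $-1$ and is trivial on $G$. Then (6) gives $H_3(W;\mathbb Q_\chi)=0$.

Let $W$ act through $\chi$ on a free group $F_2$ of rank two, with $-1$ inverting both basis elements. The group $\Gamma=F_2\rtimes W$ is locally indicable and has a finite $4$-dimensional classifying space. The Hochschild–Serre spectral sequence gives
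$$H_4(\Gamma;\mathbb Q)=H_3(W;\mathbb Q_\chi^2)=0.$$
Top-dimensional integral homology is free abelian, so $H_4(\Gamma;\mathbb Z)=0$. Since $F_2\times\ker\chi$ has index two in $\Gamma$, the Künneth formula gives $b_4^{(2)}(\Gamma)=b_3^{(2)}(W)\ge1$. ∎

## 6. Knots: proof of Theorem D

González-Acuña [GA] proved that every finitely generated group that is the normal closure of one element is a quotient of a knot group.

Let $T$ be the trefoil group. It is the normal closure of a meridian, and its commutator subgroup is free of rank two. Identify that subgroup with $F$, and induce the action of $F$ on $N$ up to $T$. This gives the twisted wreath product
$$J=\Bigl(\bigoplus_{T/F}N\Bigr)\rtimes T .$$
Here $T$ permutes the summands transitively, and $F$ acts on the summand at the trivial coset as it does in $G$. The group $J$ is locally indicable and contains $G$. It is generated by $G$ and $T$, so it is finitely generated.

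Killing the meridian kills $T$, and so identifies $N$ with a copy that commutes with it. As $N$ is perfect, the quotient is trivial. Thus $J$ is the normal closure of the meridian.

By Proposition 3.1, there is a non-zero column $\xi$ over $\mathcal D_J$ with $A\xi=0$. Let $M\subseteq\mathcal D_J$ be the left $\mathbb ZJ$-module generated by its entries. Since $\xi=(1-A)\xi$, we have $M=I_JM$. Hence the finitely generated group $M\rtimes J$ is also the normal closure of the meridian. There is therefore a knot group $\pi$ with an epimorphism $\pi\to M\rtimes J$.

The first coordinate of this epimorphism is a $1$-cocycle $\pi\to M\subseteq\mathcal D_J$. It is non-zero on the kernel of $\pi\to J$, where every coboundary vanishes. So $H^1(\pi;\mathcal D_J)\ne0$. This space is dual to $H_1(\pi;\mathcal D_J)$, whose dimension is the first $\ell^2$-Betti number of the $J$-cover of the knot exterior. ∎

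## 7. Remaining questions

Our examples refute the universality assertion of the conjecture. They do not decide whether Hughes-free division rings always exist in positive characteristic. They also leave two restricted forms of universality open.

1. Is every bi-orderable group Lewin?
2. Does $b_1^{(2)}(H)\le b_1(H)-1$ hold for every non-trivial finitely generated locally indicable group $H$?
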